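\documentclass{article} \textheight8.5in \textwidth6.5in
\oddsidemargin0in \usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma} \newtheorem{thr}{Theorem} \newtheorem{cor}{Corollary}
\begin{document}

\title{Time Complexity of Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}  
\maketitle

\begin{abstract}
The classes of bounds that can be the space complexities of a recursive
function are characterized in [Levin 96]; see also [Schnorr Stumpf 75, Meyer
Winklmann 79, Seiferas Meyer 95]. For space this characterization is accurate
to an additive constant, which is best possible. For the time of multitape
Turing Machines it loses a factor $\log t$, inherited from the simulation of
[Hennie Stearns 66]. The same factor is lost in the special case of the
Compression Theorem [Geske Huynh Seiferas 91].

We reduce this factor to $\log t/\log\log t$. The theorem is proved for a scale
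of measures with time at one end and Levin's original space theorem at the
other. The main step improves the Hennie--Stearns bound itself: a universal
two-tape machine simulates $t\ge s$ steps on $s$ cells in time
$O(t\log s/\log\log s)$ and space $O(s)$. This also narrows the gap in the time
hierarchy theorem, for all constructible bounds and almost everywhere. The
appendix shows that no on-line simulation can do better.
\end{abstract}

\section*{Some Remarks}

A {\em machine} is a deterministic Turing Machine with any finite alphabet and
any finite number of tapes, one head on each. Inputs are binary words, and
$l(x)$ is the length of $x$. Let $T_A(x)$ be the number of steps of $A$ on $x$,
and $S_A(x)$ the number of cells that hold the input or are ever scanned. Both
are $\infty$ if $A$ does not halt.

Fix $d\in\{1,2,\ldots,\infty\}$. The {\em cost} $p_A(x)$ is the least integer
$u>l(x)$ with $S_A(x)\le u$ and $T_A(x)\le u^d$. For $d=\infty$ the last
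condition is dropped. If $A(x)$ does not halt, $p_A(x)=\infty$. Up to constant
factors, the cost is time (at least that of reading the input) for $d=1$ and
space for $d=\infty$. The other values of $d$ bound both resources at once.
The relation $p_A(x)\le u$ is decidable. A function is {\em simple} if it is
the cost of some machine. For $d=1$ these are, up to constant factors, the
time-constructible functions exceeding $l(x)$.

Fix also an r.e.\ set $D$ of words, for instance all words. The letters $F,G$
denote partial recursive functions with domain $D$. We write $f\prec g$ if
$f\le Cg$ on $D$ for some constant $C$. As in [Levin 96], a machine {\em
computes} $F$ if it outputs $F(x)$ for each $x\in D$ on which it halts. With
binary logarithms, put
\[ \lambda(s)=\frac{\log(s+16)}{\log\log(s+16)} . \]
This function increases, and $\lambda(Cs)=O(\lambda(s))$ for constant $C$. Two
classes of simple functions are attached to $F$:
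\begin{itemize}
\item $p\in M_F$ if some $A$ computes $F$ with $p_A\prec p$;
\item $p\in N_F$ if some $A$ computes $F$ with $S_A\prec p$ and, for finite
$d$, with $T_A\prec p^d\lambda(p)$.
\end{itemize}
Thus $M_F$ is the class of complexities of $F$, and $N_F$ allows an extra
factor $\lambda$ in time and none in space. For $d=\infty$ they coincide.

{\bf Note:} A diagonalizing machine has a fixed number of tapes and must
simulate machines with more. This is the source of the loss. Constant factor
accuracy is available in models without this obstacle, such as Pointer Machines
[Levin 96, Levin 20]. The time hierarchy is also tight when the number of tapes
is fixed and at least two [F\"urer 84]. For smooth bounds, padding narrows the
gap in the usual, infinitely often, hierarchy [Ruby Fischer 65]; see also
[Paul 79]. These results do not give lower bounds on almost all inputs against
all multitape machines.

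\section*{Formulation of the Theorems.}

The first theorem is a Compression Theorem for a bound $G$ that need not be
simple.

\begin{thr} For every $G$ there is a $\{0,1\}$-valued $F$ such that every
machine computing $F$ has cost $\succ G$, and every simple $p\succ G$ belongs
to $N_F$. \end{thr}

For $d=1$ this says that $F$ requires time $\Omega(G)$ on all inputs, and is
computable in time $O(p\log p/\log\log p)$ for each simple $p\succ G$.

The converse loses nothing. Its proof is Levin's and is included for
completeness. It shows that Theorem~1 treats the general case, including
functions with speed-up [Blum 67].

\begin{thr} For every $F$ there is a $G$ such that $M_F$ consists of the
simple functions $p\succ G$. \end{thr}

Following [Levin 96], call a class $M$ of simple functions {\em canonical} if:
\begin{enumerate}
\item some member of $M$ is finite on $D$;
\item $M$ contains every simple $h$ with $h\succ\min(f,g)$ for some $f,g\in M$;
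\item the set of machines $B$ with $p_B\in M$ is $\Sigma^0_2$.
\end{enumerate}

\begin{thr} Every $M_F$ is canonical. For every canonical $M$ there is a
$\{0,1\}$-valued $F$ with $M_F\subseteq M\subseteq N_F$. \end{thr}

For $d=\infty$, Theorems 1--3 are Theorems 1--4 of [Levin 96], with their
constant factor accuracy. The gain is for finite $d$, where the Hennie--Stearns
simulation gives only $\log p$ in place of $\lambda(p)$. It comes from the next
theorem.

\begin{thr} There are a two-tape machine $U$ and a recursive function $C$ with
the following property. Given a machine $A$ and an input $x$, $U$ reproduces
the steps of $A(x)$ one after another. If the first $\tau$ steps use $\sigma$
cells, counting the input, then $U$ reproduces them in time
$C(A)(\tau+\sigma)\lambda(\sigma)$ and space $C(A)\sigma$. If $A$ has halted by
then, $U$ halts with the same output within these bounds. \end{thr}

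When the bound is simple, the factor $\lambda$ can be moved to the other side.
This gives the customary form of a hierarchy theorem.

\begin{cor} Let $d=1$, and let $t$ be simple and finite on $D$. Some
$\{0,1\}$-valued $F$ is computable in time $O(t)$, while every machine $A$
computing it has $p_A\lambda(p_A)\succ t$. \end{cor}

So the hypothesis $t'\log t'=o(t)$ of the time hierarchy theorem, in both its
usual and its almost everywhere form, weakens to
$t'\log t'/\log\log t'=o(t)$.

Whether $\lambda$ can be replaced by a constant in Theorems 1 and 3 remains
open. It cannot be lowered by a faster on-line simulation. Say that a machine
{\em serves} $k$ stacks of bits if it receives push and pop commands on a
one-way input, and prints the answer to each pop before reading the next
command.

\begin{thr} Any fixed number of stacks can be served with two work tapes, in
time $O(N\lambda(N))$ for $N$ commands. Every machine serving $c+1$ stacks with
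$c$ work tapes needs worst-case time $\Omega(N\lambda(N))$ for infinitely many
$N$. \end{thr}

The best earlier bounds known to me are $O(N\log N)$ [Hennie Stearns 66] and
$\Omega(N(\log N)^{1/(c+1)})$ [Paul 82].

\section*{Proofs.}

\subsection*{The simulation (Theorem 4)}

We split the computation recursively into time intervals, and hand each interval
only the memory it can reach. This scheme goes back to [Pippenger Fischer 79];
see [Balasubramanian Majumdar 26, Section 2.1] for a version credited there to
Shalunov and Kouck\'y. Splitting into $r$ parts leaves only $\log t/\log r$
levels, but normally makes each level $r$ times more expensive. The new step is
to forecast the motion of the heads and lay out the data in advance.
Lemma~1 shows that the forecast seldom fails. It is an instance of the
orthogonality of martingale differences; a similar square sum over scales
measures the flatness of curves in [Jones 90].

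\paragraph{Model.} A {\em stack machine} has a finite control and $k$ stacks of
bits, each with infinitely many zeros at the bottom. In one step it reads the
top bits, changes its state, and replaces each top bit by a word of length 0, 1
or 2.

Convert $A$ to a stack machine by cutting each tape at the head into two stacks.
Code the symbols by blocks of equal length, with zeros for the blank. One step
of $A$ becomes a bounded number of steps. Let the stack machine mark the cells
that $A$ uses. Let its state announce each step of $A$, each new cell, the
halting of $A$, and whether the output is 1. After that it makes idle steps.

The conversion is effective. In this subsection, the constants in $O(\cdot)$ are
bounded by a fixed polynomial in the length of the resulting transition table.
This makes $C(A)$ recursive.

\paragraph{Conventions.} Fix an integer $r\ge4$. A {\em call of level $m$}
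performs $t=r^m$ steps of the stack machine. It receives the table, the state,
and words $W_1,\ldots,W_k$ holding the top $2t$ bits of the stacks. If $m>0$, it
also receives $r$ and $t$ in unary. It returns the new state and the modified
words. These data suffice, since no stack drops by more than $t$ in $t$ steps.

A call works inside a {\em frame}: $Kt$ cells of the first tape, with marked
ends. The constant $K$ is chosen below. The second tape is scratch space, and is
blank whenever a call starts or returns. With its help, each of the following
takes time linear in the length of the tape region involved:
\begin{itemize}
\item copying or shifting a word;
\item marking every $g$-th cell of a word, where $g$ is given in unary (put $g$
on the second tape and use it as a ruler);
\item distributing the marked pieces of a word into successive marked slots, or
collecting them back, in either order (hold the word on the second tape and
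pass once over the slots).
\end{itemize}

\paragraph{Construction.} A call of level 0 looks up one step in the table. A
call of level $m>0$ computes $b=t/r$ and makes $r$ {\em rounds}. Each round
contains one call of level $m-1$.

The rounds are grouped into {\em phases}. A phase has a {\em forecast}
$e=(e_1,\ldots,e_k)$ of the change of the stack heights per round, with
$|e_j|\le b$. The first phase has forecast $0$ and lasts one round. The height
changes observed in that round are the forecast of all later phases.

Suppose a phase starts after $i$ rounds. Each $W_j$ then has at least
$2t-ib\ge3b+(r-i)b$ bits. Cut off its top $3b$ bits and call them {\em buffer}
$j$. Prepare $r-i$ {\em packets}, each consisting of $k$ slots of $b$ cells. (The
number $(r-i)b$ is kept in unary. Take $k$ copies of it and divide them with the
ruler $b$.) If $e_j<0$, cut $r-i$ further pieces of length $|e_j|$ from the top
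of $W_j$. Put them in slot $j$ of the first, second, \ldots\ packet, in the
order in which they were cut. The other slots are empty. During the phase the
frame has the form
\[ \fbox{\strut store}\fbox{\strut used packets}\fbox{\strut desk}
   \fbox{\strut unused packets}\;. \]
The store holds the remainders of the $W_j$ and the parameters of the call. The
desk holds the buffers, the table, the state, $e$ and $b$ in unary, a flag for
the first phase, and room for one frame of level $m-1$. If $b>1$, it also holds
$r$; note that then $r\le b$. A round has three parts.
\begin{enumerate}
\item[(a)] Move the top $2b$ bits of each buffer into the inner frame, supply
the other arguments, and make the call. Put the returned words back on top of
the buffers.
\item[(b)] Take the unused packet adjacent to the desk. If $e_j<0$, attach the
content of its slot $j$ to the bottom of buffer $j$. If $e_j>0$, move the lowest
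$e_j$ bits of buffer $j$ into that slot.
\item[(c)] Interchange the desk and this packet, which is now used.
\end{enumerate}
A phase other than the first ends when the packets run out, or when, after a
round, some buffer has length outside $[2b,4b]$. At the end of any phase the
words $W_j$ are reassembled. The unused packets show how many rounds remain. If
none remain, the call returns.

Each buffer has at least $2b$ bits before (a), at least $b$ before (b), and never
more than $6b$. So all these operations are possible. Between rounds, the current
word $W_j$ consists of its stored remainder, then the contents of its slots, then
its buffer. The slots are read over the unused packets from last to first if
$e_j<0$, and over the used packets from first to last if $e_j>0$. Hence the call
is correct.

Apart from the inner frame, the data occupy at most $K_0t$ cells, where $K_0$ is
a fixed multiple of the length of the table. The inner frame takes $Kb\le Kt/4$
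cells, so $K=2K_0$ suffices. Its ends are marked as frame ends only while the
inner call runs. Every inner call returns to (a), and the caller finds what it
needs on the surrounding desk. Thus the recursion needs no other memory.

The desk and a packet have length $O(b)$. So a round takes time $O(b)$, not
counting its inner call. Starting or ending a phase takes $O(k)$ of the linear
time operations above, and hence time $O(t)$. Therefore {\em the work of a call,
excluding its inner calls, is $O(t)$ times the number of its phases}.

\paragraph{Counting the phases.} Let $e$ be the vector of height changes in the
first round of a call of positive level. The call is {\em steady} if, in every
round and for every $j$, the height change of stack $j$ is within $b/r$ of
$e_j$. In the second phase, a round changes the length of buffer $j$ by exactly
this deviation. So the buffers of a steady call stay within $b$ of their initial
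length $3b$, and the call has two phases. Any call has at most $r$ phases. Write
$|I|$ for the number of steps performed by a call $I$.

\begin{lem} Among a call of $t$ steps and all its descendants, the unsteady
calls $I$ satisfy $\sum|I|\le2kr^3t$. \end{lem}

{\bf Proof.} Let $v_I\in[-1,1]^k$ be the vector of height changes during $I$,
divided by $|I|$. Put $E(I)=|I|\,\|v_I\|^2$, with the Euclidean norm. Let $I$
have inner calls $J_1,\ldots,J_r$, of $b$ steps each. Then $v_I$ is the mean of
the $v_{J_i}$, so
\[ \sum_iE(J_i)-E(I)=b\sum_i\|v_{J_i}-v_I\|^2\ \ge\ 0 . \]
If $I$ is unsteady, then $\|v_{J_i}-v_{J_1}\|>1/r$ for some $i$. The terms $1$
and $i$ alone then make the right side at least $b/(2r^2)=|I|/(2r^3)$. Sum the
identity over all calls of positive level. The left sides telescope to at most
the sum of $E$ over the $t$ calls of level 0, which is at most $kt$.
\hfill$\square$\medskip

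The steady calls of any one level take time $O(t)$ in total, and so do the calls
of level 0. By Lemma 1, the unsteady calls of all levels take time
$O(r\cdot r^3t)$. So a call of level $m$, with all its descendants, takes time
\[ O\bigl((m+r^4)\,t\bigr). \]

\paragraph{The machine $U$.} It stores the stacks as finite words, without
their bottom zeros, and works in epochs. At the start of an epoch, let $s$ be 16
plus the total length of these words. Take
$r=\max(4,\lfloor(\log s)^{1/5}\rfloor)$, and let $t=r^m$ be the largest power
of $r$ not exceeding $s$. Then $m+r^4=O(\lambda(s))$.

$U$ pads the stacks with zeros where necessary, extracts their top $2t$ bits,
makes one call of level $m$, and puts the results back. Outside the call this
takes time $O(s)=O(rt)$, including the computation of $r$ and $t$. So the epoch
takes time $O(t\lambda(s))$ and space $O(s)$. If $A$ has halted, $U$ decodes the
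output and halts.

Every epoch begun during the first $\tau$ steps of $A$ has $s=O(\sigma)$. All
but the last of them perform $O(\tau)$ steps in total, and the last performs
$O(\sigma)$. This proves Theorem 4.

The steps are performed in their true order, at level 0. Lemma 1 does not depend
on how they are chosen. So they may equally be dictated by commands from a
one-way input, which proves the first half of Theorem 5. \hfill$\square$

\subsection*{The complexity classes (Theorems 1--3)}

The method of weighted programs and cancellation is that of [Levin 96]. We
arrange it so that the factor $\lambda$ is paid only once.

\begin{lem} There are a machine $V$ and a recursive positive integer function
$C'$ with the following property. Given $A$, $x$ and $u>l(x)$ in binary, $V$
decides whether $p_A(x)\le u$. If so, it finds $p_A(x)$ and tells whether the
output is $1$. It uses space at most $C'(A)u$ and, for finite $d$, time at most
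$C'(A)u^d\lambda(u)$. \end{lem}

{\bf Proof.} Run $U$, counting the steps and the cells of $A$ on extra tapes.
Stop when the cells exceed $u$ or the steps exceed $u^d$. For $d=\infty$, replace
$u^d$ by a bound $2^{O(u)}$ on the number of configurations of $A$ with at most
$u$ cells. The binary counters take space $O(u)$ and amortized constant time per
update. If $A$ halts, they determine $p_A(x)$, by arithmetic on numbers of
$O(\log u)$ bits. Now apply Theorem 4. \hfill$\square$

\begin{lem} For any machines $A,B$ there is a machine $Q$ with
$\min(p_A,p_B)\le p_Q\prec\min(p_A,p_B)$, whose output, when it halts, is that
of $A$ or of $B$. \end{lem}

{\bf Proof.} Give $Q$ enough tapes to run $A$ and $B$ directly. Starting from
$u=l(x)+1$ and doubling $u$, run both under the limits of Lemma 2 until one of
them halts. The last $u$ is at most $2\min(p_A,p_B)$, and for finite $d$ the
times form a geometric series. The run of $Q$ contains a complete run of $A$ or
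of $B$, which gives the left inequality. \hfill$\square$\medskip

By Lemma 3 and induction, condition 2 extends to minima of any finite number of
members of $M$.

\paragraph{Canonical classes.} The class $M_F$ satisfies condition 1 because $F$
is recursive on $D$, and condition 2 by Lemma 3. Further, $p_B\in M_F$ iff there
are $A$ and a constant $c$ such that, for all $x\in D$ and all $u$,
\[ \bigl(A(x)\mbox{ halts}\Rightarrow A(x)=F(x)\bigr)\quad\mbox{and}\quad
   \bigl(p_B(x)\le u\Rightarrow p_A(x)\le cu\bigr). \]
Violations of this can be enumerated, which gives condition 3.

The class of simple $p\succ G$ is canonical too. For condition 1, take a machine
that computes $G(x)$ and then visits $G(x)$ cells. Condition 2 is clear. For
condition 3, use the implication $p_B(x)\le u\Rightarrow G(x)\le cu$ as above.
Hence Theorem 1 follows from Theorem 3, whose second half we now prove.

\paragraph{Conventions.} Let $M$ be canonical, with
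$p_B\in M\Longleftrightarrow\exists a\forall n\,R(a,n,B)$ for a recursive $R$. A
{\em clock} is a pair $(B,a)$. It is {\em true} if $R(a,n,B)$ holds for all $n$,
and {\em false} otherwise. So $M$ consists of the costs of the true clocks.

Make an effective list of {\em entries}. The even entries are all the clocks,
and entry 0 is a true clock whose cost is finite on $D$. The odd entries are all
the machines, called {\em candidates}. Let $A_i$ be the machine of entry $i$,
and put
\[ p_i=p_{A_i},\qquad w_i=2^iC'(A_i). \]

Let $\Phi$ be a partial recursive function, to be chosen below. A machine $H$
prints the triples $(i,A_i,w_i)$ in increasing order of $i$, and in between it
searches for entries to delete. It deletes a clock on finding that the clock is
false. It deletes a candidate on finding $y\in D$ where the candidate and $\Phi$
both halt, with different results. An entry that is never deleted is {\em
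permanent}.

An entry is {\em live at $x$} if it is printed, and not deleted, during the first
$\lfloor\log(l(x)+1)\rfloor$ steps of $H$. For each $k$ and all long enough $x$,
the live entries $i\le k$ are exactly the permanent ones. Entry 0 is live whenever
any entry is.

\paragraph{Construction.} A candidate $k$ {\em wins} at $x\in D$ if it is live
at $x$ and
\[ w_kp_k(x)<w_ip_i(x)\quad\mbox{for all clocks $i<k$ live at $x$.} \]
A winner halts on $x$, since $p_0(x)$ is finite. Put $F(x)=1$ if there is a
winner and the least winner outputs something other than 1. Put $F(x)=0$
otherwise.

For each true clock $j$, define a machine $B_j$. On input $x$ it runs $A_j$
directly, on tapes of its own, and finds $P=w_jp_j(x)$. It lists the live
entries, and for each of them it computes
\[ q_i=\min(w_ip_i(x),P). \]
To do so it applies Lemma 2 with $u=\lfloor P/w_i\rfloor$. If $u\le l(x)$, then
$q_i=P$ and no test is needed. Next, $B_j$ looks for the least live candidate
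$k>j$ with $q_k<q_i$ for all live clocks $i<k$. It outputs 1 if $k$ exists and
the output of $A_k(x)$ is not 1. Otherwise it outputs 0.

If $j$ is live, the comparison includes $q_k<q_j=P$. So it singles out exactly
the winners greater than $j$. In particular, $B_0$ halts on all of $D$ and
computes $F$. The program of $B_0$ is obtained effectively from a program for
$\Phi$. By the Recursion Theorem we may choose $\Phi$ to be the function computed
by $B_0$. Then $\Phi=F$ on $D$.

\begin{lem} Each candidate wins at only finitely many $x\in D$. \end{lem}

{\bf Proof.} Let $k$ win at an $x\in D$ so long that all live entries $i\le k$
are permanent. The least winner at $x$ is then permanent. But it halts on $x$
with an output different from $F(x)$, so $H$ eventually deletes it.
\hfill$\square$

\paragraph{The inclusion $M_F\subseteq M$.} A machine $A$ computing $F$ is a
permanent candidate $k$. By Lemma 4, at all long $x\in D$ it is live and does not
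win. For these $x$,
\[ w_kp_A(x)\ \ge\ \min\{p_i(x):\ i<k\mbox{ is a true clock}\}. \]
The right side is finite on $D$, so a constant factor absorbs the finitely many
other $x$. By condition 2, $M$ contains every simple $p\succ p_A$.

\paragraph{The inclusion $M\subseteq N_F$.} Let $p=p_j$ for a true clock $j$.
At all long $x\in D$ the clock $j$ is live and, by Lemma 4, no candidate below $j$
wins. So $B_j$ computes $F$ once a finite table is added for the short inputs.

Finding $P$ takes space $O(P)$ and, for finite $d$, time $O(P^d)$. The list of
live entries has $O(\log P)$ symbols, so handling it and doing the arithmetic
take $(\log P)^{O(1)}$ steps. Each test takes space at most $C'(A_i)P/w_i\le P$,
and all tests reuse the same cells. For finite $d$ their total time is at most
\[ \sum_iC'(A_i)\,(P/w_i)^d\,\lambda(P)\ \le\ \sum_i2^{-i}P^d\lambda(P)
   \ \le\ 2P^d\lambda(P). \]
Copying $x$ before a test and erasing afterwards change this by a constant
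factor only, since $l(x)<u$ in every test performed. As $P=w_jp(x)$, we get
$p\in N_F$. This proves Theorems 3 and 1. \hfill$\square$

\paragraph{Proof of Corollary 1.} Repeat the construction without clocks. Let a
live candidate $k$ win at $x$ if the run of $U$ on $A_k$ and $x$, including the
writing of this input, ends within $t(x)/2^k$ steps. Define $F$ from the least
winner as before. A machine can find $t(x)$ directly and then make all these runs
in total time $O(t(x))$. Use this machine in place of $B_0$ to choose $\Phi$.

Lemma 4 holds with the same proof. So if $A=A_k$ computes $F$, its run takes more
than $t(x)/2^k$ steps for all long $x\in D$. By Theorem 4, the run takes
$O(p_A\lambda(p_A))$ steps. \hfill$\square$

\paragraph{Proof of Theorem 2.} Use the clocks of the canonical class $M=M_F$.
If $D$ is finite, $M$ contains all simple functions, and $G=1$ on $D$ will do.
Otherwise enumerate $D$ without repetition as $x_0,x_1,\ldots$\ Let $g_k(x_s)$ be
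the minimum of $p_i(x_s)$ over the clocks $i\le k$ not shown false by any
$n\le s$. It is computable, since $p_0(x_s)$ is finite.

Enumerate all pairs $(Z_k,c_k)$ of a machine and a positive integer. At stage $s$,
choose the least $k\le s$, not chosen before, with $c_kp_{Z_k}(x_s)<g_k(x_s)$, and
put $G(x_s)=g_k(x_s)$. If there is no such $k$, put $G(x_s)=g_s(x_s)$.

The index of $g$ used at stage $s$ tends to infinity. So for each true clock $j$
we have $G\le p_j$ at all but finitely many points, and hence $G\prec p_j$.
Conversely, let $G\le c_kp_{Z_k}$ on $D$. Then $k$ is never chosen, and after some
stage no smaller index is chosen either. For large $s$ it follows that
$c_kp_{Z_k}(x_s)\ge g_k(x_s)$, and the latter is the minimum over the true clocks
$i\le k$. Thus $p_{Z_k}\in M$. \hfill$\square$

\section*{Appendix (the on-line lower bound).}

We prove the second half of Theorem 5. The counting of overlap is from
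[Aanderaa 74], and its combination with incompressibility is from [Paul Seiferas
Simon 81]. What is added is a sequence of commands with small independent shifts
at every scale.

\paragraph{Model.} Fix a machine with $c$ work tapes that serves $k=c+1$ stacks.
The constants in $O(\cdot)$ depend only on this machine. Each step belongs to the
command most recently read. For a large integer $L$, put $\rho=L^{3k}$ and
$n=\rho^L$. Then $\lambda(4kn)=\Theta(L)$. Fix a word $X$ of length $2kn$ whose
Kolmogorov complexity is at least its length.

\paragraph{Construction.} First push $X$, putting $2n$ bits on each stack. Then
issue one {\em block} of level $L$, defined as follows. A block of level 0 pops
each stack once. A block of level $m>0$ consists of a {\em shift} followed by
$\rho$ blocks of level $m-1$, its {\em children}. The shift pops stack $j$ exactly
$a_j$ times, for $j=1,\ldots,k$. The vector $a$ is uniform on
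$\{0,\ldots,\rho^m/L-1\}^k$, independently for all blocks.

A block of level $m$ pops each stack between $\rho^m$ and $2\rho^m$ times. So
there are at most $4kn$ commands. Suppose the machine serves every such sequence
in at most $\varepsilon Ln$ steps, where $\varepsilon\le1/4$. We derive a
contradiction for a small fixed $\varepsilon$ and all large $L$.

\paragraph{Overlap.} For a child $J$ of a block $I$, let $\omega(J)$ be the number
of cells scanned both during $J$ and during the part of $I$ before $J$. Charge
each such cell to its first scan in $J$. Then $I$ is the least block containing
both this scan and the previous scan of the same cell. So no scan is charged
twice, and $\sum_J\omega(J)\le c\varepsilon Ln$, summed over all levels.

Choose $m$ uniformly from $\{2,\ldots,L\}$, and then $J$ uniformly among the
blocks of level $m-1$. Let $I$ be the parent of $J$, and put $b=\rho^{m-1}$. The
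expectations of $\omega(J)/b$, ${\rm time}(J)/b$ and ${\rm time}(I)/(\rho b)$ are
at most $2c\varepsilon$, $\varepsilon L$ and $\varepsilon L$. By Markov's
inequality, with probability at least $1/4$,
\[ \omega(J)\le8c\varepsilon b,\qquad{\rm time}(J)\le Lb,\qquad
   {\rm time}(I)\le L\rho b. \eqno(*) \]
Hence we can fix $m$, $J$ and all shifts except that of $I$, so that $(*)$ holds
for at least $(\rho b/L)^k/4$ values $a$ of the remaining shift. Neither the
configuration at the start of $I$ nor the commands of $J$ depend on $a$.

\paragraph{Too few heads.} Cut each tape into pieces of $Lb$ cells. By $(*)$, at
the start of $J$ each head lies in one of at most $3\rho$ pieces, which do not
depend on $a$. So a single $c$-tuple of pieces is shared by at least
\[ \frac{(\rho b/L)^k}{4(3\rho)^c}\ \ge\ \Bigl(\frac{bL^2}4\Bigr)^k \]
of these values $a$. Among them, some coordinate $a_j$ takes at least $bL^2/4$
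different values. Select $q=\lfloor L^2/4\rfloor$ of the vectors so that their
$j$-th coordinates are pairwise at least $b$ apart. In the corresponding $q$ runs,
the first $b$ bits popped from stack $j$ during $J$ form $q$ disjoint segments of
$X$.

Now describe $X$ by the following data.
\begin{enumerate}
\item The parameters, the positions of these segments, and the bits of $X$
outside them. This takes $2kn-qb+O(q\log n)$ bits.
\item The commands of $J$, and the contents at the start of $I$ of the $c$ chosen
pieces and their neighbors. This takes $O(Lb)$ bits.
\item For each of the $q$ runs, the state and the head positions at the start of
$J$, and the cells counted by $\omega(J)$ with their contents at that moment. On
each tape these cells form an interval, being the intersection of two intervals.
So this takes $O(\varepsilon b+\log n)$ bits per run.
\end{enumerate}
A cell scanned during $J$ is either listed in item 3 or has not changed since the
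start of $I$. In the latter case it is covered by item 2, because
${\rm time}(J)\le Lb$. So the machine can be replayed through $J$ in each of the
$q$ runs, and this recovers the missing segments.

Since $L=o(q)$ and $\log n=o(\rho)=o(b)$, the description has length
$2kn-qb\,(1-O(\varepsilon)-o(1))$. For small $\varepsilon$ and large $L$ this
contradicts the choice of $X$. \hfill$\square$

\section*{References}
{\small\begin{description}\itemsep0pt
\item[{[Aanderaa 74]}] S.~Aanderaa. On $k$-tape versus $(k-1)$-tape real time
computation. {\em SIAM-AMS Proc.} 7:75--96, 1974.
\item[{[Balasubramanian Majumdar 26]}] A.R.~Balasubramanian, R.~Majumdar.
Pushdown reachability requires $N^2$ time on multitape Turing machines.
arXiv:2611.27814.
\item[{[Blum 67]}] M.~Blum. A machine-independent theory of the complexity of
recursive functions. {\em J.~ACM} 14:322--336, 1967.
\item[{[F\"urer 84]}] M.~F\"urer. Data structures for distributed counting.
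{\em JCSS} 28:231--243, 1984.
\item[{[Geske Huynh Seiferas 91]}] J.~Geske, D.~Huynh, J.~Seiferas. A note on
almost-everywhere-complex sets and separating deterministic-time-complexity
classes. {\em Inform.\ and Comput.} 92:97--104, 1991.
\item[{[Hennie Stearns 66]}] F.~Hennie, R.~Stearns. Two-tape simulation of
multitape Turing machines. {\em J.~ACM} 13:533--546, 1966.
\item[{[Jones 90]}] P.~Jones. Rectifiable sets and the traveling salesman
problem. {\em Invent.\ Math.} 102:1--15, 1990.
\item[{[Levin 96]}] L.~Levin. Computational complexity of functions.
{\em Theoret.\ Comput.\ Sci.} 157:267--271, 1996; arXiv:1411.3010. Russian
original, 1974.
\item[{[Levin 20]}] L.~Levin. Fundamentals of computing. arXiv:2005.06436.
\item[{[Meyer Winklmann 79]}] A.~Meyer, K.~Winklmann. The fundamental theorem of
complexity theory. {\em Math.\ Centre Tracts} 108:97--112, 1979.
\item[{[Paul 79]}] W.~Paul. On time hierarchies. {\em JCSS} 19:197--202, 1979.
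\item[{[Paul 82]}] W.~Paul. On-line simulation of $k+1$ tapes by $k$ tapes
requires nonlinear time. {\em Inform.\ and Control} 53:1--8, 1982.
\item[{[Paul Seiferas Simon 81]}] W.~Paul, J.~Seiferas, J.~Simon. An
information-theoretic approach to time bounds for on-line computation.
{\em JCSS} 23:108--126, 1981.
\item[{[Pippenger Fischer 79]}] N.~Pippenger, M.~Fischer. Relations among
complexity measures. {\em J.~ACM} 26:361--381, 1979.
\item[{[Ruby Fischer 65]}] S.~Ruby, P.~Fischer. Translational methods and
computational complexity. {\em 6th Symp.\ on Switching Circuit Theory and
Logical Design}, 173--178, 1965.
\item[{[Schnorr Stumpf 75]}] C.P.~Schnorr, G.~Stumpf. A characterization of
complexity sequences. {\em Z.~Math.\ Logik Grundlagen Math.} 21:47--56, 1975.
\item[{[Seiferas Meyer 95]}] J.~Seiferas, A.~Meyer. Characterization of
realizable space complexities. {\em Ann.\ Pure Appl.\ Logic} 73:171--190, 1995.
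\end{description}}

\end{document}
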